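\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}
\def\PP{{\mathbb{P}}}
\def\cC{{\mathcal{C}}}
\def\cJ{{\mathcal{J}}}
\def\cX{{\mathcal{X}}}
\def\cT{{\mathcal{T}}}
\def\cZ{{\mathcal{Z}}}
\def\cO{{\mathcal{O}}}
\def\cM{{\mathcal{M}}}
\def\Res{{\operatorname{Res}}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Algebraic cycles on the powers of the Jacobian of a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $n$-th exterior power of the Ceresa cycle is nonzero modulo algebraic equivalence for every complex curve of genus $g$ with at least $2g-1+n$ moduli. For a very general curve this gives nontrivial classes of every Beauville level up to $g-2$ in the Griffiths groups of the powers of the Jacobian. We also treat Pontryagin products, linear relations between products of modified diagonals, and curves on abelian surfaces. The proof rests on the smoothness of a cubic form attached to a general pencil of holomorphic differentials.
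\end{abstract}

\maketitle

\section{Introduction}\label{int}
The linear systems of a curve force relations between the cycles which the curve defines on its Jacobian. This paper goes in the opposite direction: it shows that long products of these cycles survive on the powers of the Jacobian. We fix the notation in 1.1 and describe earlier work in 1.2. The results are stated in 1.3, and 1.4 outlines the proof.

\subsection{} All varieties are complex and all cycles have rational coefficients. We write $A(X)$ for the Chow ring of a smooth projective variety $X$ modulo algebraic equivalence. For an Abelian variety, Beauville's theorem \cite{Be1} splits $A^p(X)$ into the subspaces $A^p_{(i)}(X)$ on which $k^*=k^{2p-i}$ for all $k\in\Z$. We call $i$ the \emph{level}. Cycles of level $i\geq 1$ are homologically trivial, and those of level $i\geq2$ are also invisible to the Abel--Jacobi map.

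Let $C$ be a smooth projective curve of genus $g\geq 3$ with Jacobian $J$. Its class in $A^{g-1}(J)$ is a sum $C_{(0)}+\ldots+C_{(g-1)}$, with $k_*C_{(i)}=k^{i+2}C_{(i)}$. We write $*$ for the Pontryagin product and $z^{\times n}$ for the exterior product $z\times\ldots\times z$. The class $C_{(1)}$ is a linear combination of the images of the Ceresa cycle $C-C^-$ under homotheties. Hence $C_{(1)}^{\times n}\neq 0$ implies $(C-C^-)^{\times n}\neq 0$.

\subsection{} Colombo and van Geemen \cite{CG} showed that a $g^1_d$ kills $C_{(i)}$ for $i\geq d-1$. Thus $C_{(i)}=0$ on every curve as soon as $2i\geq g$. Herbaut \cite{He} found the relations which a $g^r_d$ imposes in Beauville's tautological ring \cite{Be2}. Polishchuk \cite{Po} found relations valid on all curves, and conjectured that a very general curve satisfies no others.

To prove that a cycle is not algebraically trivial is a problem of a different nature. For a very general curve, Ceresa \cite{Ce} proved that $C_{(1)}\neq 0$, and Fakhruddin \cite{Fa} that $C_{(2)}\neq0$ when $g\geq 11$. Voisin \cite{Vo} introduced an infinitesimal invariant for algebraic equivalence, and used plane curves to obtain $C_{(i)}\neq 0$ for $g>i(i+3)/2$. This reaches levels of order $\sqrt{2g}$. Exterior products were studied by Rosenschon and Saito \cite{RS} under genericity assumptions on one of the factors. In a power $z^{\times n}$ all the factors depend on the same parameters, and indeed Kahn and Sebastian \cite{KS} proved that a high enough power of the Ceresa cycle vanishes. Their argument gives $C_{(1)}^{\times n}=0$ for $n>\binom{2g}{3}$. For nonvanishing results on $C^n$ modulo rational equivalence, see \cite{Dr}.

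\subsection{} We say that $C$ \emph{has $m$ moduli} if the smallest subvariety of $\cM_g$ which is defined over $\overline{\Q}$ and contains $[C]$ has dimension $m$. A very general point of a subvariety of dimension $m$ has at least $m$ moduli. Our main result is the following.

\begin{theo}\label{main}
Let $n\geq 1$, and let $C$ be a curve of genus $g$ with at least $2g-1+n$ moduli. Then
\[ C_{(1)}^{\times n}\neq 0 \quad\textrm{ in } A^{n(g-1)}_{(n)}(J^n). \]
In particular, $(C-C^-)^{\times(g-2)}$ is not algebraically trivial for a very general curve.
\end{theo}

The hyperelliptic locus has dimension $2g-1$ and $C_{(1)}$ vanishes on it, so the constant $2g-1$ cannot be lowered. The theorem says that each modulus beyond this threshold allows one more factor. The case $n=1$ belongs to the theory of adjoint forms of Collino and Pirola \cite{CP}; see also \cite{PZ}.

One can trade copies of $J$ for Pontryagin products.

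\begin{theo}\label{pontryagin}
Let $k_1,\ldots,k_r$ be positive integers. If $C$ is a very general curve of genus $g\geq k_1+\ldots+k_r+2\max_j k_j$, then
\[ C_{(1)}^{*k_1}\times\ldots\times C_{(1)}^{*k_r}\neq 0\quad\textrm{ in } A(J^r). \]
\end{theo}

So $A(J^r)$ is nonzero in all levels up to about $\frac{r}{r+2}\,g$. We can also exclude linear relations. Let $\Gamma\in A^2(C^3)$ be the modified diagonal of Gross and Schoen \cite{GS}. Each partition $P$ of $\{1,\ldots,3n\}$ into triples defines a product $\Gamma_P\in A^{2n}(C^{3n})$ of $n$ copies of $\Gamma$. Let $\Pi_n$ be the representation of $\mathfrak{S}_{3n}$ over $\Q$ which has these partitions as a basis. We index the irreducible representations by the partitions $\mu=(\mu_1\geq\mu_2\geq\ldots)$ of $3n$, the trivial one being $(3n)$.

\begin{theo}\label{independence}
Let $h\geq 3$, and let $C$ be a very general curve of genus $g\geq n+(h-1)(h-2)$. The map $\Pi_n\rightarrow A^{2n}(C^{3n})$ which sends $P$ to $\Gamma_P$ is injective on the sum of the isotypic components with $\mu_1\leq h$.
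\end{theo}

In section \ref{app} we apply the method to curves with a $g^r_d$ and to curves on an Abelian surface.

These theorems do not determine all the relations. They do not settle Polishchuk's conjecture, and we do not know whether $C_{(1)}^{\times(g-1)}$ vanishes.

\subsection{} Let $\omega_1,\omega_2$ be holomorphic forms on $C$ without a common zero, and let $W$ be the pencil they span. The first order deformations along which both forms remain holomorphic make up a space isomorphic to $H^0(K_C)/W$, of dimension $g-2$. This space carries the cubic form
\begin{equation}\label{cubic}
F(\alpha,\beta,\gamma)=\sum_{\omega_1(z)=0}\Res_z\ \frac{\alpha\beta\gamma}{\omega_1\omega_2}\ .
\end{equation}
For a curve moving on an Abelian surface, it is the cubic which Donagi and Markman \cite{DM} attach to a Lagrangian fibration. We show that the Hessian determinant of $F$ on an $n$-dimensional space of deformations obstructs the algebraic triviality of $C_{(1)}^{\times n}$. The same pencil serves for all $n$ factors. We then show that $F$ is smooth for a general pencil on \emph{any} nonhyperelliptic curve, so that this determinant is nonzero on every subspace.

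Section \ref{reminder} recalls how forms are integrated over a family of cycles. Section \ref{obstruction} gives a dual form of Voisin's criterion, with a direct proof. The cubic is studied in section \ref{pencils}. We prove theorems \ref{main} and \ref{pontryagin} in section \ref{products}, and theorem \ref{independence} in section \ref{diagonals}.

\section{Brief reminder about cycles in families}\label{reminder}

\subsection{}\label{pairing} Let $\cX\rightarrow S$ be a smooth projective morphism of relative dimension $N$ over a smooth variety. Fix $b\in S$, and let $X$ be the fibre above $b$. We write $\Omega^p_b=\bigwedge^pT^*_bS$ and
\[ H^{p,q}(\cX)=H^q\big(X,\Omega^p_{\cX}|_X\big). \]
These are the forms of the total space, restricted to the fibre. They make up an algebra over $\bigoplus\Omega^p_b$, which is graded commutative for the degree $p+q$.

Let $\cZ$ be a cycle of codimension $N-n$ on $\cX$. Its class in Hodge cohomology restricts to an element of $H^{N-n,N-n}(\cX)$. We multiply this element by $\Theta\in H^{p,n}(\cX)$, and apply the projection $\Omega_{\cX}^{N+p-n}|_X\rightarrow \Omega_b^{p-n}\otimes K_X$ followed by the trace $H^N(X,K_X)\rightarrow\C$. The result is a form
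\[ \langle\cZ,\Theta\rangle\in\Omega_b^{p-n}. \]
We set $\langle\cZ,\Theta\rangle=0$ for $\Theta\in H^{p,q}(\cX)$ with $q\neq n$. The usual properties of the cycle class and of the trace give the following rules.

\smallskip
\noindent a) The pairing depends only on the rational equivalence class of $\cZ$, and it commutes with pullback by a morphism $S'\rightarrow S$ of smooth varieties.

\noindent b) We have $\langle\cZ,\lambda\Theta\rangle=\lambda\wedge\langle\cZ,\Theta\rangle$ for $\lambda\in\Omega^1_b$.

\noindent c) We have $\langle\phi_*\cZ,\Theta\rangle=\langle\cZ,\phi^*\Theta\rangle$ for a morphism $\phi$ of smooth projective families over $S$.

\noindent d) On a fibre product over $S$, we have $\langle\cZ_1\times\cZ_2,\ p_1^*\Theta_1\cdot p_2^*\Theta_2\rangle=\langle\cZ_1,\Theta_1\rangle\wedge\langle\cZ_2,\Theta_2\rangle$.

\subsection{}\label{jacobians} Let $\cC\rightarrow S$ be a family of smooth curves with a section, embedded by this section in its Jacobian $\cJ$. Let $C$ be the fibre above $b$. We put $E=H^0(K_C)$, so that $H^{0,1}(\cJ)=H^1(\cO_C)=E^*$. A tangent vector $\xi\in T_bS$ acts through its Kodaira--Spencer class in $H^1(T_C)=H^0(K_C^2)^*$. It sends $\omega\in E$ to the linear form $\xi\omega:\omega'\mapsto\xi(\omega\omega')$.

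Let $(\xi_i)$ be a basis of $T_bS$ and $(\lambda_i)$ the dual basis. There is an exact sequence
\[ 0\rightarrow\Omega^1_b\rightarrow H^{1,0}(\cJ)\rightarrow E\rightarrow\Omega^1_b\otimes E^*\rightarrow H^{1,1}(\cJ). \]
Comparison with the same sequence for $\cC$ shows that the connecting map is $\omega\mapsto\pm\sum\lambda_i\otimes\xi_i\omega$. Therefore
\begin{equation}\label{relation}
\sum_i\lambda_i\cdot(\xi_i\omega)=0\quad\textrm{ in }H^{1,1}(\cJ),\textrm{ for all }\omega\in E.
\end{equation}
If all the $\xi_i\omega$ vanish, then $\omega$ has a unique lift $\tilde\omega\in H^{1,0}(\cJ)$ whose pullback by the zero section is zero. By uniqueness $k^*\tilde\omega=k\tilde\omega$. We also have $k^*e=ke$ for $e\in E^*$.

\subsection{}\label{specialization} A family of cycles over a smooth connected base which is algebraically trivial on the very general fibre is algebraically trivial on every fibre (\cite{Fu}, section 20.3). As in \cite{Ce}, we apply this to the Jacobians of the curves of compact type. When the curve degenerates to a chain of smooth curves $C_a$, the Jacobian becomes $\prod J_a$. The class $[C]$ becomes the sum of the classes $[C_a]$, each one placed in its own factor.

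\section{An obstruction to algebraic equivalence}\label{obstruction}
We say that a class $\Theta\in H^{p,q}(\cX)$ is \emph{saturated} if $\lambda\Theta=0$ for all $\lambda\in\Omega^1_b$. Multiples and pullbacks over $S$ of a saturated class are saturated. The next statement is dual to a special case of Voisin's theorem \cite{Vo}.

\begin{theo}\label{criterion}
Let $\cX\rightarrow B$ be a smooth projective family over a smooth connected variety. Let $\cZ$ be a cycle of relative dimension $n$ which is algebraically trivial on the very general fibre. There is a dense open set $B^\circ\subset B$ with the following property. For every $b\in B^\circ$, every smooth locally closed subvariety $S$ of dimension $n$ through $b$, and every saturated class $\Theta\in H^{2n,n}(\cX_S)$, we have $\langle\cZ_S,\Theta\rangle=0$.
\end{theo}

\begin{proof} The cycle is algebraically trivial on the geometric generic fibre. So there are an \'etale morphism $B'\rightarrow B$ with $B'$ nonempty, a smooth projective family of connected curves $\cT\rightarrow B'$ with two sections $s_0,s_1$, and a cycle $\mathcal{G}$ on $\cX\times_B\cT$, such that $s_1^*\mathcal{G}-s_0^*\mathcal{G}$ is rationally equivalent to $\cZ_{B'}$. Let $B^\circ$ be the image of $B'$. By rule a) we may replace $S$ by an \'etale neighbourhood of $b$, and assume that all these data are given over $S$.

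Let $T$ be the fibre of $\cT$ above $b$. We regard $\cX\times_S\cT$ as a family over $\cT$, and pair $\mathcal{G}$ with the pullback of $\Theta$ at each point of $T$. The construction of \ref{pairing} can be carried out on $X\times T$ at once, so we obtain a section
\[ \eta\in H^0\big(T,\Omega^n_{\cT}|_T\big). \]
Let $\lambda_1,\ldots,\lambda_n$ be a basis of $\Omega^1_b$. These forms remain independent at each point of $T$. As $\Theta$ is saturated, rule b) gives $\lambda_i\wedge\eta=0$ for all $i$. Hence $\eta=f\,\lambda_1\wedge\ldots\wedge\lambda_n$ for a regular function $f$ on $T$. This function is constant, and rule a) yields $\langle\cZ_S,\Theta\rangle=s_1^*\eta-s_0^*\eta=0$.
\end{proof}

\section{The cubic form of a pencil of differentials}\label{pencils}

\subsection{} Let $W=\langle\omega_1,\omega_2\rangle\subset E$ be a base point free pencil, and let $W^\perp\subset E^*$ be its annihilator. We put
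\[ T_W=\{\xi\in H^1(T_C)\ \mid\ \xi\omega_1=\xi\omega_2=0\}. \]
For $\xi\in T_W$ and $\omega\in E$ we have $\xi\omega\in W^\perp$.

The affine open sets $U_i=\{\omega_i\neq0\}$ cover $C$. For $\alpha\in E$, let $\xi_\alpha\in H^1(T_C)$ be the class of the \v{C}ech cocycle $\alpha/\omega_1\omega_2$. Serre duality for this covering is the sum of the residues at the zeros of $\omega_1$. In the notation (\ref{cubic}), this means that
\begin{equation}\label{serre}
\xi_\alpha(\beta\gamma)=F(\alpha,\beta,\gamma).
\end{equation}
The cocycle is a coboundary when $\alpha\in W$. So the symmetric form $F$ is defined on $E/W$, and $\xi_\alpha$ belongs to $T_W$. The following lemma is the adjoint construction of \cite{CP}.

\begin{lem}\label{adjoint}
a) The map $\alpha\mapsto\xi_\alpha$ is an isomorphism from $E/W$ onto $T_W$.

\noindent b) Let $\cC\rightarrow S$ be a family whose Kodaira--Spencer map at $b$ takes its values in $T_W$. For $e\in W^\perp$, put $c(e)=\langle\cC,\tilde\omega_1\tilde\omega_2\,e\rangle\in\Omega^1_b$. The value of $c(e)$ on a tangent vector of class $\xi_\alpha$ is $\pm e(\alpha)$, with a sign which depends only on conventions.
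\end{lem}

\begin{proof} Let $0\rightarrow\cO_C\rightarrow\mathcal{E}\rightarrow K_C\rightarrow0$ be the extension defined by $\xi\in T_W$. The forms $\omega_i$ lift to sections $\sigma_i$ of $\mathcal{E}$, and $\alpha=\sigma_1\wedge\sigma_2$ is a section of $\det\mathcal{E}=K_C$. Over $U_i$ the extension is split by $\sigma_i/\omega_i$. Write $\sigma_i=(h_i,\omega_i)$ in a local splitting. Then
\[ \frac{\sigma_1}{\omega_1}-\frac{\sigma_2}{\omega_2}=\frac{h_1\omega_2-h_2\omega_1}{\omega_1\omega_2}=\frac{\alpha}{\omega_1\omega_2}\ , \]
so $\xi=\pm\xi_\alpha$ and the map in a) is onto. Now $T_W$ is the annihilator of the image of $W\otimes E\rightarrow H^0(K_C^2)$, and this map kills $\omega_1\otimes\omega_2-\omega_2\otimes\omega_1$. Hence $\dim T_W\geq(3g-3)-(2g-1)=g-2$, which proves a).

For b), rule a) of \ref{pairing} allows us to assume that $S$ is a curve. Then $\mathcal{E}=\Omega^1_{\cC}|_C$, and we take for $\sigma_i$ the restriction of $\tilde\omega_i$. By rule c), the value of $c(e)$ is the Serre pairing of $\sigma_1\wedge\sigma_2$ with $e$.
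\end{proof}

\subsection{} We will have no control over the tangent space to our family of curves. This is why we need the following property of $F$.

\begin{theo}\label{smooth}
Let $C$ be a nonhyperelliptic curve and $W\subset E$ a general pencil. For every $\alpha\in E$ which does not belong to $W$, the linear form $F(\alpha,\alpha,\cdot)$ is nonzero. In other words, the cubic hypersurface $F=0$ in $\PP(E/W)$ is smooth.
\end{theo}

\begin{proof} We use the general position theorem (\cite{ACGH}, chapter III) for the canonical curve. It says that the divisor $Z$ of a general form $\omega_1$ consists of $2g-2$ distinct points, any $g-1$ of which are linearly independent. Let $E'$ be the image of $E$ in $H^0(K_C|_Z)$. It has dimension $g-1$, and
\begin{equation}\label{zeros}
\textrm{a nonzero element of }E'\textrm{ vanishes at no more than }g-2\textrm{ points of }Z.
\end{equation}
The space $H^0(K_C|_Z)$ carries the nondegenerate symmetric form
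\[ (x,y)=\sum_{z\in Z}\Res_z\ \frac{xy}{\omega_1}\ . \]
Multiplication by a function on $Z$ is self-adjoint for this form. The subspace $E'$ is isotropic by the residue theorem, so it is its own orthogonal.

Let $\omega_2$ be a form without zeros on $Z$, with image $x\in E'$. For $\alpha\in E$, let $t$ be the function $\alpha/\omega_2$ on $Z$. It is constant if and only if $\alpha\in W$. We have $F(\alpha,\alpha,\gamma)=(t^2x,\gamma)$, which vanishes for all $\gamma$ if and only if $t^2x\in E'$. So it suffices to prove that the variety
\[ Y=\{(x,t)\in E'\times\C^Z\ \mid\ x\textrm{ has no zero},\ t\textrm{ is not constant},\ tx\in E',\ t^2x\in E'\} \]
does not dominate $E'$.

Suppose that it does. By generic smoothness there is a point $(x,t)\in Y$ at which every $\dot x\in E'$ lifts to a tangent vector $(\dot x,\dot t)$. The two elements
\[ u=\dot t\,x+t\,\dot x\quad\textrm{ and }\quad v=2t\,\dot t\,x+t^2\dot x \]
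then belong to $E'$, and $t^2\dot x=2tu-v$. This shows that $t^2E'\subset E'+tE'$. So $E'+tE'$ is stable under multiplication by $t$, and so is its orthogonal
\[ M=\{y\in E'\ \mid\ ty\in E'\}. \]
As $x\in M$, the product of $x$ by any polynomial in $t$ lies in $E'$. Since $t$ is not constant, one of its nonempty level sets has at most $g-1$ points. The characteristic function of this set is a polynomial in $t$. Its product with $x$ is a nonzero element of $E'$ with at least $g-1$ zeros, which contradicts (\ref{zeros}).
\end{proof}

\begin{lem}\label{hessian}
With the assumptions of theorem \ref{smooth}, let $L$ be any nonzero subspace of $E/W$. For general $\omega\in E$, the quadratic form $F(\cdot,\cdot,\omega)$ is nondegenerate on $L$.
\end{lem}

\begin{proof} By theorem \ref{smooth}, these forms define a linear system of quadrics without base points on $\PP(L)$. This settles the case $\dim L=1$. Otherwise, the general member is smooth by Bertini's theorem.
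\end{proof}

\section{Products of Ceresa cycles modulo algebraic equivalence}\label{products}

\subsection{}\label{setting} Let $\cC\rightarrow S$ be a family of pointed curves with $\dim S=n$. We assume that the Kodaira--Spencer map identifies $T_bS$ with a subspace of $T_W$, for some base point free pencil $W$. We denote by $\cJ^n$ the fibre power over $S$, and by $p_j$ its projections. For $e_1,\ldots,e_n\in E^*$ we define
\[ [e_1\wedge\ldots\wedge e_n]=\sum_{\pi\in\mathfrak{S}_n}\operatorname{sgn}(\pi)\ p_1^*e_{\pi(1)}\cdots p_n^*e_{\pi(n)}\ \in\ H^{0,n}(\cJ^n). \]

\begin{lem}\label{saturated}
a) For every $\omega\in E$, the class $[\xi_1\omega\wedge\ldots\wedge\xi_n\omega]$ is saturated.

\noindent b) If $n=g-2$ and $C$ is not hyperelliptic, then $[e_1\wedge\ldots\wedge e_n]$ is saturated for every basis $(e_i)$ of $W^\perp$.
\end{lem}

\begin{proof} The relation (\ref{relation}) holds on each factor of $\cJ^n$. It follows that
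\begin{equation}\label{wedge}
\sum_i\lambda_i\ [\xi_i\omega\wedge\theta]=0\quad\textrm{ for all }\omega\in E\textrm{ and }\theta\in{\textstyle\bigwedge^{n-1}}E^*.
\end{equation}
If $\theta$ is the product of the $\xi_j\omega$ for $j\neq l$, only the term $i=l$ remains. This proves a).

For b), put $\epsilon=e_1\wedge\ldots\wedge e_n$, and let $\theta$ be the contraction of $\epsilon$ with a form $\omega'\in E$. Since $\xi_i\omega\in W^\perp$, we have $\xi_i\omega\wedge\theta=\xi_i(\omega\omega')\,\epsilon$. So (\ref{wedge}) says that $[\epsilon]$ is killed by the linear form $\xi\mapsto\xi(\omega\omega')$. By Max Noether's theorem the products $\omega\omega'$ span $H^0(K_C^2)$, hence these linear forms span $\Omega^1_b$.
\end{proof}

Choose rational numbers $a_1,\ldots,a_g$ such that $\sum_k a_kk^{i+2}$ equals $1$ for $i=1$, and $0$ for the other $i\in\{0,\ldots,g-1\}$. The cycle $\cC_{(1)}=\sum a_k\,k_*\cC$ restricts to $C_{(1)}$ on each fibre. For $e_1,\ldots,e_n\in W^\perp$ we put
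\begin{equation}\label{theta}
\Theta=\Big(\prod_{j=1}^np_j^*(\tilde\omega_1\tilde\omega_2)\Big)\cdot[e_1\wedge\ldots\wedge e_n]\ \in\ H^{2n,n}(\cJ^n).
\end{equation}
The operator $k^*$ multiplies $\tilde\omega_1\tilde\omega_2\,e$ by $k^3$. So rule c) gives $\langle\cC_{(1)},\tilde\omega_1\tilde\omega_2\,e\rangle=c(e)$, and rule d) gives
\begin{equation}\label{value}
\langle\cC_{(1)}^{\times n},\Theta\rangle=n!\ c(e_1)\wedge\ldots\wedge c(e_n).
\end{equation}

\subsection{} We now prove theorem \ref{main}. Let $Y\subset\cM_g$ be the smallest subvariety defined over $\overline{\Q}$ which contains the given curve. A very general point of $Y$ is the conjugate of this curve by an automorphism of $\C$, and such a conjugation preserves algebraic equivalence. So it is enough to treat the very general point of $Y$.

As $\dim Y>2g-1$, the variety $Y$ is not contained in the hyperelliptic locus. We can therefore find a smooth connected variety $B$, dominant and generically finite over $Y$, which carries a family of pointed nonhyperelliptic curves with injective Kodaira--Spencer map. Suppose that $\cC_{(1)}^{\times n}$ is algebraically trivial on the very general fibre. Take $b$ in the open set $B^\circ$ of theorem \ref{criterion}, and a general pencil $W$ on the curve above $b$. By lemma \ref{adjoint},
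\[ \dim\,(T_bB\cap T_W)\ \geq\ (2g-1+n)+(g-2)-(3g-3)\ =\ n. \]
Choose independent vectors $\xi_i=\xi_{\alpha_i}$, for $1\leq i\leq n$, in this intersection. Let $S\subset B$ be a smooth locally closed subvariety through $b$ whose tangent space is their span. Let $\omega$ be given by lemma \ref{hessian} for the span of the $\alpha_i$, and define $\Theta$ by (\ref{theta}) with $e_i=\xi_i\omega$.

The class $\Theta$ is saturated by lemma \ref{saturated} a). On the other hand, lemma \ref{adjoint} and (\ref{serre}) show that $c(e_i)$ takes the value $\pm F(\alpha_i,\alpha_j,\omega)$ on $\xi_j$. So (\ref{value}) becomes
\[ \langle\cC_{(1)}^{\times n},\Theta\rangle=\pm\,n!\ \det\big(F(\alpha_i,\alpha_j,\omega)\big)\ \lambda_1\wedge\ldots\wedge\lambda_n\ \neq\ 0. \]
This contradicts theorem \ref{criterion}. \qed

\subsection{}\label{several} The same construction applies to several curves which vary independently. Let $n_1,\ldots,n_m$ be positive integers with sum $n$. For each $a$, choose a family $\cC_a\rightarrow B_a$ of pointed nonhyperelliptic curves of genus $n_a+2$, over a smooth connected base, with bijective Kodaira--Spencer map. Put $B=\prod B_a$. At any point $b=(b_a)$ we can choose a base point free pencil $W_a$ on each curve $C_a$, and a smooth subvariety $S_a\subset B_a$ with tangent space $T_{W_a}$ at $b_a$. We put $S=\prod S_a$.

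Let $(e_{a,i})_i$ be a basis of $W_a^\perp$. By lemma \ref{adjoint}, the $n$ forms $c(e_{a,i})$ are a basis of $\Omega^1_b=T_b^*S$. By lemma \ref{saturated} b), the class $[e_{a,1}\wedge\ldots\wedge e_{a,n_a}]$ is killed by $T^*_{b_a}S_a$. Hence the product over $a$ of the classes (\ref{theta}) is saturated, and by (\ref{value}) it pairs nontrivially with the product of the cycles $(\cC_a)_{(1)}^{\times n_a}$. Theorem \ref{criterion} gives, for very general $C_1,\ldots,C_m$,
\begin{equation}\label{kunneth}
(C_1)_{(1)}^{\times n_1}\times\ldots\times(C_m)_{(1)}^{\times n_m}\neq0\quad\textrm{ in }A\big(J_1^{n_1}\times\ldots\times J_m^{n_m}\big).
\end{equation}

\subsection{} We deduce theorem \ref{pontryagin}. Put $m=\max k_j$, and for $1\leq a\leq m$ let $n_a$ be the number of indices $j$ with $k_j\geq a$. Then $\sum(n_a+2)=\sum k_j+2m\leq g$. We specialize $C$ to a chain made of very general curves $C_a$ of genus $n_a+2$ and, if necessary, of one more curve. We then project the $j$-th copy of the Jacobian onto $J_1\times\ldots\times J_{k_j}$.

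By \ref{specialization}, the class $C_{(1)}^{*k_j}$ becomes a sum of terms
\[ \frac{k_j!}{i_1!\cdots i_{k_j}!}\ (C_1)_{(1)}^{*i_1}\times\ldots\times(C_{k_j})_{(1)}^{*i_{k_j}}\qquad\textrm{ with }i_1+\ldots+i_{k_j}=k_j. \]
The homothety $l$ of the factor $J_a$ multiplies such a term by $l^{3i_a}$. So when we expand the product over $j$, the terms belong to distinct eigenspaces for the homotheties of the factors. If the product were zero, each term would be zero. But the term in which all the exponents equal $1$ is a nonzero multiple of (\ref{kunneth}). \qed

\section{Relations between products of modified diagonals}\label{diagonals}
This section is devoted to the proof of theorem \ref{independence}. We fix a nonzero element $x=\sum x_P\,P$ in the sum of the isotypic components of $\Pi_n$ with $\mu_1\leq h$.

\subsection{} Let $V$ be a complex vector space placed in odd degree, so that $\mathfrak{S}_{3n}$ acts on $V^{\otimes3n}$ with the Koszul signs. Grouping the factors according to a partition $P$ gives a map $V^{\otimes3n}\rightarrow\bigwedge^n\bigwedge^3V$. By linearity we obtain a map
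\[ x_V:V^{\otimes3n}\rightarrow{\textstyle\bigwedge^n\bigwedge^3}V=\Pi_n\otimes_{\mathfrak{S}_{3n}}V^{\otimes3n},\qquad w\mapsto x\otimes w, \]
which is natural in $V$. We take $\dim V=h$. By Schur--Weyl duality, the representation indexed by $\mu$ occurs in $V^{\otimes3n}$ exactly when $\mu_1\leq h$. So $x_V\neq0$.

Let $f_1,\ldots,f_h$ be a basis of $V^*$. There is a set $\Sigma$ of $n$ triples $i<j<k$ such that
\begin{equation}\label{monomial}
\Big(\bigwedge_{(i,j,k)\in\Sigma}(f_i\wedge f_j\wedge f_k)\Big)\circ x_V\neq0.
\end{equation}
We sort these triples according to the pair $(i,j)$. This gives $m\leq\binom{h-1}{2}$ nonempty groups, of cardinals $n_1,\ldots,n_m$. By assumption $\sum(n_a+2)=n+2m\leq g$.

\subsection{} Suppose that $\sum x_P\Gamma_P$ is algebraically trivial for the very general curve. The image of $\Gamma$ in $J^3$ is
\[ \sum_{\emptyset\neq I\subset\{1,2,3\}}(-1)^{3-\#I}\ \delta_{I*}[C], \]
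where $\delta_I:J\rightarrow J^3$ is the identity on the coordinates in $I$ and zero on the others. We push the relation forward to $J^{3n}$. We then specialize to a chain which contains curves $C_a$ of genus $n_a+2$, and project to the product of their Jacobians. We keep the notation of \ref{several}, with $\cJ=\prod\cJ_a$ and $\cC=\sum\cC_a$, and still write $\Gamma_P$ for the cycles on $\cJ^{3n}$ built from $\cC$. The cycle $\cZ=\sum x_P\Gamma_P$ is algebraically trivial on the fibres. We choose $b$ in the open set of theorem \ref{criterion}.

Let $U\subset H^{1,0}(\cJ_S)\oplus H^{0,1}(\cJ_S)$ be the space whose basis consists of the lifts $\tilde\omega_{a,1},\tilde\omega_{a,2}$ of the bases of the pencils $W_a$, and of the classes $e_{a,i}$. Define
\[ \kappa:{\textstyle\bigwedge^3}U\rightarrow\Omega^1_b,\qquad\kappa(u_1\wedge u_2\wedge u_3)=\langle\cC,u_1u_2u_3\rangle. \]
A product of three basis vectors can contribute only if it has type $(2,1)$ and the three vectors come from the same curve. So $\kappa$ sends $\tilde\omega_{a,1}\wedge\tilde\omega_{a,2}\wedge e_{a,i}$ to $c(e_{a,i})$, and kills the other basis elements. Therefore $\bigwedge^n\kappa$ is a nonzero multiple of the linear form
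\[ \bigwedge_{a,i}\big(\tilde\omega_{a,1}^*\wedge\tilde\omega_{a,2}^*\wedge e_{a,i}^*\big), \]
where the stars denote the dual basis. By the definition of the groups, there is a linear map $V\rightarrow U$ which pulls this form back to the one in (\ref{monomial}), up to sign. By naturality, $\varphi=\bigwedge^n\kappa\circ x_U$ is nonzero.

\subsection{} A tensor $w=u_1\otimes\ldots\otimes u_{3n}\in U^{\otimes3n}$ defines the class $\prod p_j^*u_j$ on $\cJ_S^{3n}$. The elements of $U$ are killed by the zero map of $\cJ$, so only the terms $I=\{1,2,3\}$ contribute to the pairing with $\Gamma_P$. Rules c) and d) then give $\langle\cZ,w\rangle=\varphi(w)$.

Choose a tensor product $w$ of basis vectors with $\varphi(w)\neq0$. The form $\varphi$ transforms by the determinant under each group $GL(W_a^\perp)$. So each $e_{a,i}$ occurs exactly once in $w$, and $w$ has type $(2n,n)$. Let $\Theta$ be the alternating sum of the tensors obtained from $w$ by permuting $e_{a,1},\ldots,e_{a,n_a}$, for all $a$. Then
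\[ \langle\cZ,\Theta\rangle=n_1!\cdots n_m!\ \varphi(w)\neq0. \]
For each $a$, the class $\Theta$ is a multiple of a pullback of $[e_{a,1}\wedge\ldots\wedge e_{a,n_a}]$. It is therefore saturated, which contradicts theorem \ref{criterion}. \qed

\section{Curves with a $g^r_d$, curves on Abelian surfaces, and low genus}\label{app}

\subsection{} Let $\rho=g-(r+1)(g-d+r)$, and assume that $3-g\leq\rho<0$. By a theorem of Steffen \cite{St}, every component of the locus of curves with a $g^r_d$ has codimension at most $-\rho$ in $\cM_g$. For the very general curve of any such component, theorem \ref{main} gives
\[ C_{(1)}^{\times(g-2+\rho)}\neq0. \]
In particular, a very general $d$-gonal curve with $3\leq d\leq g/2+1$ satisfies $C_{(1)}^{\times(2d-4)}\neq0$. This level is twice the largest one which the theorem of Colombo and van Geemen allows for a component $C_{(i)}$.

\subsection{} The method also applies to some families with far fewer than $2g$ moduli.

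\begin{theo}\label{surface}
Let $X$ be an Abelian surface, and let $|L|$ be a complete linear system on $X$ which contains a smooth connected curve of genus $g\geq3$. For very general $C\in|L|$, we have $C_{(1)}^{\times(g-2)}\neq0$ in $A(J^{g-2})$.
\end{theo}

\begin{proof} The bundle $L$ is ample and $\dim|L|=g-2$. On a smooth member $C$, the pencil $W=H^0(\Omega^1_X)$ has no base point. Its forms extend to the family, so the Kodaira--Spencer map takes its values in $T_W$.

The kernel of $H^0(N_{C/X})\rightarrow H^1(T_C)$ consists of the translations. As $L$ is ample, no nonzero translation is tangent to $|L|$. So the tangent space to $|L|$ is identified with $T_W$.

The general member is not hyperelliptic. Indeed, the hyperelliptic involution acts as $-1$ on the classes $\xi_\alpha$, and as $+1$ on the Kodaira--Spencer classes of a hyperelliptic family.

After an \'etale base change the family has a section. We define $\Theta$ by (\ref{theta}) with a basis of $W^\perp$. It is saturated by lemma \ref{saturated} b), and (\ref{value}) is nonzero by lemma \ref{adjoint}. We conclude by theorem \ref{criterion}.
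\end{proof}

When $X$ and $L$ are defined over $\overline{\Q}$, this curve is defined over a field of transcendence degree $g-2$. The conjectures of Bloch and Beilinson then predict that the cycles of level at least $g$ defined over this field vanish. If they hold, the exponent in theorem \ref{surface} is within one of the best possible.

\subsection{} Table \ref{table_levels} lists the largest levels in which theorem \ref{pontryagin} gives a nonzero class for a very general curve. For comparison, the first line gives the largest $i$ for which the gonality allows $C_{(i)}\neq0$.

\begin{table}[h]
\centering
\caption{Levels reached by theorem \ref{pontryagin} for $g\leq10$}
\label{table_levels}
\begin{tabular}{|l||c|c|c|c|c|c|c|c|}\hline
Genus & 3 & 4 & 5 & 6 & 7 & 8 & 9 & 10\\ \hline\hline
Bound for the components $C_{(i)}$ & 1 & 1 & 2 & 2 & 3 & 3 & 4 & 4\\ \hline
Level reached on $J^2$ & 1 & 2 & 2 & 2 & 3 & 4 & 4 & 4\\ \hline
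Level reached on $J^3$ & 1 & 2 & 3 & 3 & 3 & 4 & 5 & 6\\ \hline
Level reached on $J^{g-2}$ & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8\\ \hline
\end{tabular}
\end{table}

For example, let $C$ be a very general curve of genus $4$. The tautological ring of $J$ is zero in level $2$: the $g^1_3$ kills $C_{(2)}$, and the Fourier transform of $C_{(1)}^{*2}$ is a zero-cycle of degree zero. Nevertheless $C_{(1)}\times C_{(1)}$ is a class of infinite order in the Griffiths group of $J\times J$, and it lies in the kernel of the Abel--Jacobi map.

\end{document}
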